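\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Harmonic Forms for Instantons and Loop Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Witten predicted that the $L^2$ harmonic forms on the moduli spaces of $G$-instantons on the $k$-centred Taub-NUT space have the character of a tensor product of $k$ level one representations of the Langlands dual affine Lie algebra. We prove this for every compact simple group $G$ and every regular holonomy at infinity. The moduli spaces are in general neither complete nor bounded. We show that they are bi-Lipschitz to cones at the small instantons, and that a Hardy inequality for forms holds at infinity.
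\end{abstract}

\tableofcontents

\section{Introduction}

The geometric Langlands programme for complex surfaces starts from two correspondences. For a compact simple group $G$ they are, in outline,
$$
\begin{pmatrix}L^2\text{ harmonic forms}\\ \text{on moduli spaces}\\ \text{of $G$-instantons}\end{pmatrix}
\leftrightarrow
\begin{pmatrix}\text{Intersection}\\ \text{cohomology of}\\ \text{Uhlenbeck spaces}\end{pmatrix}
\leftrightarrow
\begin{pmatrix}\text{Representations of}\\ \text{the dual affine}\\ \text{algebra }\mathfrak g_{\rm aff}^\vee\end{pmatrix}.
$$
The right-hand arrow is algebraic, and was proposed by Braverman and Finkelberg \cite{BF}. The left-hand column is a space of supersymmetric states. Witten \cite{Wit} compared the two outer columns by placing the six-dimensional superconformal theory on the Taub-NUT space $X$ with $k$ centres; see also \cite{DHSV}. He concluded that each centre should contribute one level one representation. Our purpose is to prove the resulting formula for the number of harmonic forms.

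Fix a maximal torus $T\subset G$, with lattice $\Lambda=\{\nu\in\mathfrak t:\exp 2\pi\nu=1\}$. Normalise the invariant inner product so that the short coroots have square length two. Let the holonomy around the circle at infinity be $h=\exp(-2\pi\lambda)$, $\lambda\in\mathfrak t$. We assume that $h$ is \emph{regular}, that is, its centraliser has identity component $T$. Framed instantons have a magnetic charge $m\in\Lambda$ and an instanton number $n$, and they form manifolds $\cM(m,n)$ carrying the $L^2$ metric. Let $\cH(m,n)$ be the space of smooth square integrable forms on $\cM(m,n)$ that are closed and coclosed.

Let $r_j$ be the multiplicity of the $j$th positive imaginary root of $\mathfrak g_{\rm aff}^\vee$. It is the rank of $G$ if the lacing number of $G$ divides $j$, and the number of long simple roots otherwise.

\begin{theorem}\label{main}
Let $G$ be a compact connected simple Lie group, let $X$ have $k\geq1$ distinct centres, and let $h$ be regular. Each space $\cH(m,n)$ is finite-dimensional and consists of forms of middle degree, and
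\begin{equation}\label{character}
\sum_{m,n}\dim\cH(m,n)\,e^mq^n=\left(\frac{\sum_{\nu\in\Lambda}e^\nu q^{|\nu|^2/2}}{\prod_{j\geq1}(1-q^j)^{r_j}}\right)^{k}.
\end{equation}
\end{theorem}

If $G$ is simply connected, the expression in parentheses is the character of the basic representation of $\mathfrak g_{\rm aff}^\vee$ \cite[\S12.13]{Kac}. This algebra is twisted when $G$ is not simply laced. If $G$ is adjoint and simply laced, the expression is the sum of all the level one characters. The theorem concerns characters; we do not construct an action of the algebra.

For the classical groups, instantons on $X$ are described by bows and monads, through the work of Cherkis and Hurtubise \cite{CH1,CH2} and of Cherkis, Larra\'in-Hubach and Stern \cite{CLS}. The paper \cite{CH1} ends by pointing to general structure groups, and to the correspondence above, as a next step. On the algebraic side, the stalks that we need were computed by Braverman, Finkelberg and Gaitsgory \cite{BFG}. The idea of extracting weight spaces from torus fixed points is that of hyperbolic restriction, used for instantons and Coulomb branches in \cite{BFN1,BFN2,Nak}.

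On the analytic side, Hitchin \cite{Hit} proved concentration in middle degree for a class of complete hyperk\"ahler manifolds. The computations of $L^2$ cohomology in \cite{HHM,KR,DR} are for complete metrics with known asymptotic expansions. Our spaces are incomplete, because instantons can shrink, and we know of no such expansion for them. The completion of the $L^2$ metric over a closed four-manifold was studied in \cite{GP,Fee}.

We work with the connections themselves, so that the exceptional groups need no separate treatment. Section 2 introduces the objects. In Section 3 we show that Taubes' gluing map is almost isometric, uniformly along all the strata of small instantons. This makes Cheeger's theory of cones available. In Section 4 we translate one distant cluster of curvature through $\bR^3$, and deduce a Hardy inequality. Section 5 uses it to reduce the count to the Morse theory of a moment map.

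\section{Objects of Study}

\subsection{The multi-Taub-NUT manifold}

Let $p_1,\dots,p_k\in\bR^3$ be distinct, let $\ell>0$, and put $V=\ell+\sum_j1/(2|x-p_j|)$. The manifold $X$ maps to $\bR^3$ with circle fibres, which collapse over the $p_j$. Its metric is
$$V\,dx^2+V^{-1}\theta^2,\qquad d\theta=*dV.$$
It is simply connected, complete, hyperk\"ahler, and of bounded geometry. We orient it so that the K\"ahler forms are self-dual. The generator $K$ of the circle action has period $2\pi$, and $\nabla x_a=\pm I_aK$. With $r=|x|$, the curvature is $O(r^{-3})$. We identify vector fields on $\bR^3$ with their horizontal lifts. The covariant derivatives of $K$ and of the constant fields are $O(r^{-2})$.

The following estimates hold on both $X$ and $\bR^4$. Let $\sG$ be the scalar Green's operator. Its kernel is positive and at most $C(\dist^{-2}+\dist^{-1})$ \cite{LY}. For a metric connection $A$, let $\dot H^1$ be the completion of the compactly supported sections in the norm $\|\nabla_A\phi\|_2$, and let $\|\cdot\|_{-1}$ be the dual norm. Kato's inequality and the Schur test give, for functions $W\geq0$,
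\begin{equation}\label{schur}
\int W|\phi|^2\leq\|\sG W\|_\infty\|\nabla_A\phi\|_2^2 .
\end{equation}
For $u=(\nabla_A^*\nabla_A)^{-1}f$ we have
\begin{gather}
|u|\leq\sG|f|,\qquad \sG|\nabla u|^2\leq\|u\|_\infty\sG|f|,\qquad \|\nabla u\|_2^2\leq\|u\|_\infty\|f\|_1,\label{green1}\\
\|\nabla^2u\|_2+\|\nabla u\|_4\leq C(\|f\|_2+\|u\|_\infty),\label{green2}
\end{gather}
where $C$ depends on $A$ only through $\|F_A\|_2$. The first line follows from Kato's inequality and $\frac12d^*d|u|^2=\langle f,u\rangle-|\nabla u|^2$. For the second, combine $\|\nabla u\|_4^2\leq C\|u\|_\infty\|\nabla^2u\|_2$ with
$$\|\nabla^2u\|_2^2\leq\|f\|_2^2+C\int|F_A|\big(|\nabla u|^2+|u||\nabla^2u|\big).$$
This use of the scalar Green's operator is due to Taubes \cite{Tau2}.

\subsection{Instantons on the multi-Taub-NUT}

\subsubsection{Abelian solutions and charges}

For $\nu=(\nu_1,\dots,\nu_k)\in\Lambda^k$, put $H=\ell\lambda+\sum_j\nu_j/(2|x-p_j|)$. Then
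$$A_\nu=\frac HV\,\theta-\alpha,\qquad d\alpha=*dH,$$
is a smooth anti-self-dual $T$-connection with holonomy $h$ at infinity. The $L^2$ harmonic two-forms on $X$ form a space of dimension $k$ \cite{HHM}, so these are all such connections of finite action. Since $\|F\|_2^2=2\pi\int_{\bR^3\setminus\{p_j\}}\Delta(|H|^2/V)$, the action of $A_\nu$ is $4\pi^2\sum_j|\nu_j-\lambda|^2$. Near infinity $A_\nu$ depends, up to gauge and $O(r^{-2})$, only on $m=\sum_j\nu_j$. We fix one model $A_m$ for each $m$.

A \emph{framed connection} of magnetic charge $m$ is a smooth connection on a $G$-bundle that is identified with the model outside a compact set, such that $A-A_m$ lies in the Sobolev space $H^2$. We divide by isomorphisms $g$ with $g-1\in L^6$ and $\nabla g\in H^2$ near infinity. The space $\cM(m,n)$ consists of the anti-self-dual framed connections with
$$\|F_A\|_2^2=8\pi^2\big(n-\langle m,\lambda\rangle+\tfrac k2|\lambda|^2\big).$$
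Thus $A_\nu$ has $n=\frac12\sum_j|\nu_j|^2$. Every instanton of finite action with limiting holonomy $h$ admits a framing. For unitary groups this is in \cite{CLS}, and the proof of Lemma \ref{compact} gives it in general.

\subsubsection{The moduli space}

Put $D_A=d_A^*\oplus\sqrt2\,d_A^+$. The operator $D_AD_A^*$ equals $\nabla_A^*\nabla_A$ plus an algebraic term linear in $F_A^+$. At an instanton it is therefore an isomorphism from $\dot H^1$ to its dual. As for monopoles \cite{Tau1,AH}, the implicit function theorem makes $\cM(m,n)$ a smooth hyperk\"ahler manifold. Its tangent space is $T_A=\ker D_A\cap L^2$, which is finite-dimensional by Lemma \ref{decay}. The orthogonal projection $\Pi_A$ onto $T_A$ satisfies
\begin{equation}\label{proj}
\|b-\Pi_Ab\|_2=\|D_Ab\|_{-1}.
\end{equation}
From now on $\cM$ is a connected component of $\cM(m,n)$, and $\overline\cM$ is its metric completion. Constants may depend on $\cM$, but not on the point of $\cM$.

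We need one bound that survives bubbling. Uniformly in $A$ and $p\in X$,
\begin{equation}\label{kato}
\int_{B(p,1)}|F_A|\dist(p,\cdot)^{-2}\leq C.
\end{equation}
The integral is at most $C\sum_j\sqrt{E_j}$, where $E_j$ is the energy of the $j$th dyadic shell about $p$. Only boundedly many $E_j$ exceed a given small threshold. Along a run of the remaining shells, $E_j$ decays geometrically away from the ends of the run, by the neck estimate \cite[\S7.3]{DK}, \cite{Rad}. This proves \eqref{kato}, and the same argument applies on $\bR^4$.

\subsubsection{Functions and vector fields}

Let $v,v'$ be vector fields on $X$, bounded in $C^1$, and let $b,b'\in T_A$. With $*$ denoting a universal bilinear expression,
\begin{gather}
\langle\iota_vF,\iota_{v'}F\rangle=\tfrac12\langle v,v'\rangle|F|^2,\qquad D_A\iota_vF=\nabla v*F,\label{id1}\\
|\langle\iota_vd_Ab,b'\rangle_{L^2}|\leq C\int|\nabla v||b||b'|.\label{id2}
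\end{gather}
The first line expresses anti-self-duality and $d_AF=d_A^*F=0$. For the second, the part symmetric in $b,b'$ is bounded using $\iota_vd_Ab=\nabla_vb-d_A(b(v))+\nabla v*b$ and $d_A^*b'=0$. Since $d_Ab$ and $d_Ab'$ are anti-self-dual, the skew part is a multiple of $\int dv^\flat\wedge\langle b\wedge b'\rangle$.

For a Lipschitz function $\varphi$ on $X$, let $\hat\varphi(A)=\int\varphi|F_A|^2$. If $\varphi$ is unbounded, we subtract $|F_{A_m}|^2$ and take a limit of radial cutoffs. The limit exists because the relative Chern--Simons form is integrable. One has
\begin{equation}\label{dphi}
d\hat\varphi(b)=-2\langle\iota_{\nabla\varphi}F,b\rangle_{L^2}.
\end{equation}
In particular $|d\hat\varphi|\leq C\|\nabla\varphi\|_\infty$. We set
$$\mu=\widehat{x_3},\qquad \xi=\Pi_A\iota_KF,\qquad\text{so that}\qquad\nabla\mu=\pm2I_3\xi.$$
The torus $U(1)\times T$ acts on $\cM$ by rotating the fibres and the framing. The generator of $U(1)$ is $\iota_KF+d_A\phi$, where $\phi$ tends to $\lambda$. Hence $\xi$ generates a one-parameter subgroup of this torus, whose time $2\pi$ map changes the framing by $h^{\pm1}$.

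Finally, let $Y=Y(A)$ be a gauge equivariant $L^2$ one-form, and let $\partial_b$ denote variation of $A$ in the direction $b$. Write $\Pi Y=Y-D^*U$, with $U=(DD^*)^{-1}DY$. Differentiating and projecting gives the Levi-Civita derivative on $\cM$, whence
\begin{equation}\label{LC}
|\langle\nabla_b\Pi Y,b'\rangle|\leq|\langle\partial_bY,b'\rangle_{L^2}|+C\int|U||b||b'|.
\end{equation}

\subsection{Instantons on flat space}\label{flat}

Let $\cN_d$ be the moduli space of framed $G$-instantons of charge $d$ on $\bR^4$. We use the following known facts.

\begin{itemize}
\item The space $\cN_d$ is the product of $\bR^4$ and a hyperk\"ahler cone. The distance $|B|$ from an instanton $B$ to the vertex satisfies $|B|^2=c\int|x|^2|F_B|^2$ \cite{Mac}; this also follows from \eqref{dphi}. For $|x|\geq C|B|$ and $b\in T_B$, one has $|F_B|\leq C|B|^2|x|^{-4}$ and $|b|\leq C|B||x|^{-3}\|b\|_2$, with the corresponding bounds on derivatives. These come from conformal invariance and regularity at infinity \cite{DK}.
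\item For each complex structure, $\cN_d$ is the moduli space of framed $G^{\bC}$-bundles on the projective plane \cite{Don,Ban}. It is connected, and its Uhlenbeck completion is an affine variety \cite{BFG}.
\item The stalk of the intersection cohomology sheaf of this variety at the vertex lies in even degrees. Its total dimension $p(d)$ is given by
\begin{equation}\label{stalk}
\sum_dp(d)q^d=\prod_{j\geq1}(1-q^j)^{-r_j}.
\end{equation}
Indeed, by \cite[Theorem 7.10]{BFG} the sum of these stalks is the symmetric algebra on the kernel of a principal nilpotent of $\mathfrak g^\vee$, acting on the part of $\mathfrak g^\vee_{\rm aff}$ of positive loop degree. That kernel has dimension $r_j$ in loop degree $j$.
\end{itemize}

\section{Geometry at Finite Distance}

The aim of this section is to describe the bounded parts of $\overline\cM$, and the $L^2$ forms on them.

\subsection{Lumps of curvature}

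Given $\epsilon_0>0$, let $Z(A)\subset\bR^3$ consist of the origin and of all $x$ such that $A$ has energy at least $\epsilon_0$ over $B(x,1)$. We call its points \emph{lumps}. It is covered by a bounded number $N$ of balls of radius two, centred at lumps $x_1,\dots,x_N$. Put $\tau=\dist(\cdot,Z(A))$.

\begin{lemma}\label{decay}
One can choose $\epsilon_0$ and $R_0$ so that, where $\tau\geq R_0$, the fibre holonomy is close to the conjugacy class of $h$, and
$$|F_A|\leq C\tau^{-2},\qquad |b|\leq C\tau^{-2}\|b\|_2\quad(b\in T_A).$$
\end{lemma}

For a single unitary instanton the decay of curvature is proved in \cite{CLS}, also by means of a refined Kato inequality. What we need is uniformity in $A$.

\begin{proof}
Away from $Z(A)$, Uhlenbeck's regularity theorem gives $|F|\leq C\sqrt{\epsilon_0}$ and $|b|\leq C\|b\|_2$, and both tend to zero at infinity. Consider the distance from the holonomy class to that of $h$, as a function on $\bR^3$. It tends to zero, and away from the centres its gradient is bounded by the norm of $F$ on the fibre. So its $L^6$ norm is bounded, while it is $C\sqrt{\epsilon_0}$-Lipschitz away from $Z(A)$. It is therefore as small as we please on $\tau\geq R_0$, if $\epsilon_0$ is small and $R_0$ is large.

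Let $s$ be $F$ or $b$. Write $\|\cdot\|$ for the $L^2(d\theta)$ norm on a fibre, and put $z=\|s\|$. The adjoint sections that are parallel along a fibre form a Cartan subalgebra. Let $s_0$ be the projection of $s$ onto them, taken in a $K$-invariant coframe. Regularity of the holonomy gives
$$\sup_{\rm fibre}|s-s_0|\leq C(\|\nabla s\|+\tau^{-2}z).$$
The cubic term $\langle[F,s],s\rangle$ in the Bochner formula vanishes when two of its entries lie in the Cartan subalgebra. With $\Delta=-d^*d$, we get
\begin{equation}\label{bochner}
\tfrac12\Delta z^2\geq(1-\gamma)\|\nabla s\|^2-C\tau^{-3}z^2 .
\end{equation}
Here $\gamma=C\|F\|$ if $s=F$. If $s=b$, then $\gamma=C/\tau$, once the estimate for $F$ is known.

In both cases $s$ solves a Dirac equation. Take an orthonormal frame with $e_1$ along $\nabla z$ and $e_4$ vertical. Then $\nabla_1s=\sum_{a=2}^4q_a\nabla_as$, where the $q_a$ are invariant, have norm at most one, and act on the form indices. Averaging the two resulting expressions for $z|\nabla z|=\int\langle s,\nabla_1s\rangle$, with weights $\frac34$ and $\frac14$, gives $\|\nabla s\|^2\geq\frac43|\nabla z|^2$. So $\Delta z\geq-C\tau^{-3}z$.

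For $\delta>0$ consider the barrier
$$u=\sum_j\big(|x-x_j|^{-1}-|x-x_j|^{-3/2}\big)+\delta\Big(1+\sum_j|x-x_j|^{-1/2}\Big).$$
On $\tau\geq R_0$ it satisfies $\Delta u\leq-c\tau^{-5/2}u$ and $|\nabla u|\leq Cu/\tau$, uniformly in $\delta$. Enlarge $R_0$, apply the maximum principle to $z/u$, and let $\delta\to0$. This gives $\|F\|\leq C/\tau$, so that $\gamma\leq C/\tau$ for $s=F$ as well.

Now suppose that $z^{1/2}/u$ has a positive interior maximum. At that point $|\nabla z|\leq Cz/\tau$ and $\Delta z^{1/2}\leq-c\tau^{-5/2}z^{1/2}$. Then \eqref{bochner} gives $\|\nabla s\|\leq Cz/\tau$. The vertical derivative is orthogonal to the parallel sections up to $O(\tau^{-2}z)$, so $\int\langle s,q_4\nabla_4s\rangle=O(\tau^{-2}z^2)$. Averaging with weights $\frac23$ and $\frac13$ now gives
$$\|\nabla s\|^2\geq\tfrac32|\nabla z|^2-C\tau^{-3}z^2.$$
By \eqref{bochner}, $\Delta z^{1/2}\geq-C\tau^{-3}z^{1/2}$, a contradiction if $R_0$ is large. Thus the maximum is on $\tau=R_0$. Letting $\delta\to0$ bounds $z$ as required, and elliptic regularity gives the pointwise bounds.
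\end{proof}

An \emph{ideal instanton} is a pair $(A_0,\sum_jd_jy_j)$, with distinct $y_j\in X$ and $A_0\in\cM(m,n-\sum d_j)$. A sequence converges to it in the Uhlenbeck sense if it converges to $A_0$ smoothly away from the $y_j$ and in $H^2$ near infinity, after changes of gauge, with energy $8\pi^2d_j$ concentrating at $y_j$.

\begin{lemma}\label{compact}
The Hausdorff distance from $Z(A)$ to $Z(A')$ is at most $C+C\dist(A,A')$. There is a Lipschitz function $\rho\geq1$ on $\cM$ that differs from $\max\{|x|:x\in Z(A)\}$ by a bounded amount. A sequence on which $\rho$ is bounded has a subsequence converging to an ideal instanton.
\end{lemma}

\begin{proof}
Let $x\neq0$ be a lump of $A$ with no lump of $A'$ within $2t$, where $t\geq R_0$. For $\varphi=(t-|\cdot-x|)_+$ we have $\hat\varphi(A)\geq\epsilon_0(t-1)$ and $\hat\varphi(A')\leq C$. So \eqref{dphi} gives the first claim. For the second, put $\rho_0=1+\max_{Z(A)}|x|$ and
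$$\rho(A)=\sup_{A'}\big(\rho_0(A')-C\dist(A,A')\big).$$

If $\rho$ is bounded, the fibre holonomy reduces the bundle to $T$ outside a fixed ball. Its derivatives are controlled by the curvature. Hence $A=A^T+A^\perp$, with $A^\perp$ and its derivatives $O(r^{-2})$, and $F^+_{A^T}=O(r^{-4})$. Lift $K$ to the $T$-bundle by parallel transport, corrected by the logarithm of the holonomy near $\lambda$. Averaging over this circle action changes $A^T$ by $O(r^{-2})$.

The average has the form $(H/V)\theta-\alpha$, with $H\to\ell\lambda$ and $d\alpha=*dH+O(r^{-4})$. Thus $\Delta H$ is the divergence of a field that is $O(r^{-4})$ with its derivatives. The Newtonian potential gives
$$H=\ell\lambda+\frac{m'}{2r}+O(r^{-7/4}),\qquad d\alpha=*d\frac{m'}{2r}+O(r^{-11/4}).$$
Radial integration puts $A$ in the form $A_{m'}+O(r^{-7/4})$, uniformly. The holonomies of $A$ and $A_m$ differ by an $L^2$ function, so $m'=m$. The new gauge differs from the framing by a transformation with $L^2$ derivative, which has a limit in the compact centraliser of $h$. The tails are thus uniformly square integrable, and Uhlenbeck's compactness theorem \cite[\S4.4]{DK} finishes the proof.
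\end{proof}

\subsection{Gluing is almost isometric}

In this subsection the base is either $X$ or $\bR^4$. Put
$$\|f\|_*=\|f\|_1+\|f\|_2+\|\sG|f|\|_\infty,\qquad\|a\|_\diamond=\||a|^2\|_*^{1/2}.$$
By \eqref{schur},
\begin{equation}\label{mult}
\|a*\phi\|_2\leq C\|a\|_\diamond\|\nabla\phi\|_2,\qquad\|a*b\|_{-1}\leq C\|a\|_\diamond\|b\|_2 .
\end{equation}

\begin{lemma}\label{solve}
Let $A$ be a framed connection of bounded action, with $\kappa=\|F_A^+\|_*$ small. There is a unique $f$, small in $\|\cdot\|_*$, such that
$$\sS(A)=A+d_A^*u,\qquad u=(\nabla_A^*\nabla_A)^{-1}f,$$
is an instanton. It satisfies $\|u\|_\infty+\|d_A^*u\|_\diamond+\|F_{\sS(A)}-F_A\|_2\leq C\kappa$. If $A$ varies with velocity $b$, the velocity $b'\in T_{\sS(A)}$ of the instanton satisfies
$$\|b'-b\|_2\leq C\big(\kappa\|b\|_2+\|D_Ab\|_{-1}\big).$$
\end{lemma}

\begin{proof}
With $a=d_A^*u$, the equation is $\frac12f+F_A^++F_A^+*u+(a\wedge a)^+=0$. By \eqref{green1} and \eqref{green2}, $\|u\|_\infty+\|a\|_\diamond+\|\nabla a\|_2\leq C\|f\|_*$. So the equation is solved by contraction, as in \cite{Tau2}. The solution is smooth by elliptic regularity. It depends smoothly on parameters, since the linearised equation is coercive on $\dot H^1$.

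The velocity of $\sS(A)$ is $b''=b+b*u+d_A^*\dot u$, and it is orthogonal to $d^*_{\sS(A)}\dot u=d_A^*\dot u+a*\dot u$. The norm $\|d_A^*\dot u\|_2$ is comparable to $\|\nabla\dot u\|_2$. Hence \eqref{mult} gives $\|d_A^*\dot u\|_2\leq C(\kappa\|b\|_2+\|D_Ab\|_{-1})$, and the same bound follows for $\|b''-b\|_2$. Finally $b'=\Pi b''$, and $\|b'-b''\|_2$ obeys this bound by \eqref{proj} and \eqref{mult}.
\end{proof}

\begin{proposition}\label{gluing}
Let $p=(A_0,\sum_jd_jy_j)$ be an ideal instanton and let $\kappa>0$. There is a diffeomorphism $\Gamma$ from a neighbourhood of the vertex in $T_{A_0}\times\prod_j\cN_{d_j}$ onto the set of instantons in an Uhlenbeck neighbourhood of $p$, with these properties.
\begin{enumerate}
\item It preserves the metric and the three complex structures up to $\kappa$.
\item A sequence tends to the vertex exactly when its image tends to $p$.
\item If the flow of $\xi$ fixes $p$, then $\Gamma$ is equivariant.
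\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_z$, $z\in T_{A_0}$, $|z|\leq\sigma$, be a local slice through $A_0$. We choose constants in the order $\sigma\gg\delta\gg\delta'\gg\varepsilon$. ``Small'' means that it can be made arbitrarily small by these choices. Let $\cV=\{|z|<\sigma,\ |B_j|<\varepsilon\}$.

\emph{The map.} Use geodesic coordinates at $y_j$, adapted to the quaternionic structure there. Put $A_z$ in radial gauge from a fixed frame at $y_j$, and cut it off to zero as the radius decreases from $2\delta$ to $\delta$. Put $B_j$ in radial gauge from infinity, and cut it off as the radius increases from $\delta/2$ to $\delta$. Splice the two to get a connection $A'$.

The cutoffs contribute a small amount to $\|F^+_{A'}\|_*$. The metric differs from the flat one by $O(\delta^2)$ on the balls, and by \eqref{kato} this contributes $O(\delta^2)$, however the $B_j$ degenerate. So we may set $\Gamma(z,B)=\sS(A')$. All the choices can be made equivariantly.

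\emph{Its differential.} Take $b_0\in T_{A_z}$ and $b_j\in T_{B_j}$, of total norm one. Let $\zeta_j$ be a logarithmic cutoff, equal to one on $B(y_j,\delta')$ and supported in $B(y_j,\delta/2)$, so that $\|d\zeta_j\|_\diamond$ is small. Put $\zeta_0=1-\sum\zeta_j$.

Near $y_j$, the form $b_0$ and the variation of its radial gauge are bounded. Outside $B(y_j,\delta')$, the form $b_j$ and the variation of its radial gauge are small, by Section \ref{flat}. So, modulo gauge, the velocity of $A'$ is $L^2$-close to $b=\sum_{j\geq0}\zeta_jb_j$, and $\|b\|_2$ is close to one. On the support of each $\zeta_j$, the connection $A'$ is $\diamond$-close to $A_z$ or $B_j$, and the metrics are close. By \eqref{mult}, $\|D_{A'}b\|_{-1}$ is small. Lemma \ref{solve} now shows that $d\Gamma(b_0,b_1,\dots)$ is close to $b$. This proves (1).

Conversely, take a unit vector $b\in T_{\Gamma(z,B)}$. The same estimates and \eqref{proj} show that $\zeta_0b$ is close to $T_{A_z}$ and that $\zeta_jb$ is close to $T_{B_j}$. So $d\Gamma$ is onto, and $\Gamma$ is a local diffeomorphism.

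\emph{It is a covering.} As all $|B_j|\to0$, the corrections converge away from the $y_j$ to the correction of the cut-off background, by uniqueness in Lemma \ref{solve}. Thus $\Gamma(z,B)\to(A_{\gamma(z)},\sum d_jy_j)$, where $\gamma$ is $C^1$-close to the identity. Put $z_0=\gamma^{-1}(0)$.

The curvatures of $A'$ and $\Gamma(z,B)$ are $L^2$-close, and bubbling energies are quantised. So along any sequence the two bubble at the same points with the same multiplicities. In particular, if the images approach the compact set
$$Q=\big\{(A_z,\textstyle\sum d_jy_j):|z|\leq\sigma/2\big\},$$
then $|B_j|\to0$ and $|z|$ stays away from $\sigma$. It follows that $\Gamma:\cV\to\cM(m,n)$ is proper, hence a covering with possibly empty fibres, over the instantons in a neighbourhood $\cU'$ of $Q$.

\emph{It has a section.} Let $A$ be an instanton in a neighbourhood $\cU$ of $p$, chosen last. Outside the balls $B(y_j,\delta/4)$, put $A$ in Coulomb--Neumann gauge relative to $A_0$. Over the annuli use the radial trivialisation of $A_0$. The cutoffs above then split $A$ into a connection $A^{\rm out}$ on the base and framed connections $A_j^{\rm in}$ on $\bR^4$. Their self-dual curvatures are small, again by \eqref{kato}. This defines a continuous map
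$$\Psi(A)=\big(\sS(A^{\rm out}),\sS(A_j^{\rm in})\big)\in\cV .$$

The splice of $\Psi(A)$ is made of pieces that are $\diamond$-close to the pieces of $A$. They are clutched by their radial gauges, rather than by the original trivialisation. The two clutchings differ by a map $g$ with $|g-1|+\delta|dg|$ small. For the outer piece this holds because $\sS(A^{\rm out})-A_0$ is small in $C^0\cap L^2$. For an inner piece, $|u|+C|u|^2$ is subharmonic beyond radius $\delta$, so beyond radius $\delta/2$ the connection form is at most a small multiple of $\delta^2|x|^{-3}$.

Interpolating $\log g$, we can write $\Gamma\Psi(A)=A+c$, with $c$ continuous in $A$ and $\|c\|_\diamond$ small. Since $F^+_{A+tc}=(t^2-t)(c\wedge c)^+$, the instantons $\sS(A+tc)$ give a homotopy from $\Gamma\Psi$ to the identity. As $A\to p$ they accumulate only on $Q$, so the homotopy stays in $\cU'$ if $\cU$ is small. Lifting it from $\Psi$ gives a section $s$ of $\Gamma$ over $\cU$.

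The image of $s$ is open and closed in $\Gamma^{-1}(\cU)$, and $s(A)\to(z_0,\text{vertex})$ as $A\to p$. The spaces $\cN_d$ are connected cones, so the image contains a whole neighbourhood of that point. Translating $z_0$ to the origin completes the proof.
\end{proof}

By Lemma \ref{compact} and Proposition \ref{gluing}, $\overline\cM$ is the Uhlenbeck closure of $\cM$, and $\rho$ is proper on it. Every ideal instanton lies in the closure of exactly one component. In the same way, the metric completion of $\cN_d$ is its Uhlenbeck completion.

\subsection{Forms near the small instantons}

Let $\cL$ be the complex of sheaves on $\overline\cM$ whose sections are the forms $\alpha$ on the smooth part such that $\alpha$ and its distributional derivative $d\alpha$ are square integrable near each point of $\overline\cM$. These sheaves are fine, since there are Lipschitz partitions of unity.

\begin{proposition}\label{cheeger}
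The following hold.
\begin{enumerate}
\item The complex $\cL$ is the intersection cohomology complex, starting in degree zero.
\item If $\alpha,\beta$ are sections of $\cL$ whose supports meet in a compact set, then $\int d(\alpha\wedge\beta)=0$.
\item Let $\alpha_i,\beta_i$ be supported in a fixed compact set and tend weakly to zero, with $d\alpha_i,d\beta_i$ bounded in $L^2$. Then $\int\alpha_i\wedge\beta_i\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Cheeger's calculation for cones \cite{Che}; see also \cite{BL}. Let $L$ be an oriented Riemannian manifold of odd dimension, possibly incomplete. Suppose that the $L^2$ Stokes theorem holds on $L$ and that its Laplacian has discrete spectrum. Then the Stokes theorem holds at the tip of the truncated cone over $L$, and the $L^2$ complex of that cone has discrete spectrum. Its cohomology is that of $L$ in degrees less than $(\dim L+1)/2$, and is zero in the other degrees. The same holds after multiplying by a cube. This gives the axioms for (1) along the tip, and (2). It also gives (3), since a complex with discrete spectrum has a compact homotopy onto its harmonic part.

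The three statements are local and invariant under bi-Lipschitz diffeomorphisms. By Proposition \ref{gluing}, we need only treat the models $T_{A_0}\times\prod\cN_{d_j}$. Such a model is $\bR^a\times C(L)$, where $L$ is odd-dimensional and has compact completion. By Proposition \ref{gluing} for $\bR^4$, the points away from the tip have models with cones of smaller dimension. By induction, (2) and (3) hold on $\bR^{a+1}\times L$, and so on $L$, as one sees by multiplying by bump forms. Statement (3) with $\beta_i=*\alpha_i$ is Rellich's lemma, so $L$ has discrete spectrum. The cone calculation now applies.
\end{proof}

\section{Geometry at Infinity}

\subsection{Translating a cluster}

The one-form $-\iota_vF$ moves curvature along $v$. For a field $v$ that translates a cluster at distance $R$ from the others, its projection has covariant derivative of order $1/R$. The reason is that the Coulomb field of the cluster disturbs the other lumps. We need to improve this to $o(1/R)$.

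Fix $C_0$. We say that a vector field $v$ on $\bR^3$ is \emph{adapted to $A$ at scale $R$} if:
\begin{itemize}
\item $Z(A)\subset B(0,C_0R)$, and $v$ is supported in $R/C_0\leq|x|\leq C_0R$;
\item its Euclidean derivatives of order $j\leq2$ are at most $C_0R^{-j}$;
\item it is locally constant within distance $R/C_0$ of $Z(A)$.
\end{itemize}

\begin{lemma}\label{translate}
Given $C_0$ and $\kappa>0$, for large $R$ there is a linear map $v\mapsto\tilde v$ to smooth vector fields on $\cM$, such that wherever $v$ is adapted,
$$\|\tilde v+\iota_vF\|_2\leq CR^{-1/2},\qquad|\nabla\tilde v|\leq\kappa/R .$$
A trajectory of $\tilde v$ can be continued in $\cM$ for as long as $v$ stays adapted, even if $v$ depends on time.
\end{lemma}

\begin{proof}
Put $f=D\iota_vF=\nabla v*F$ and $u=(DD^*)^{-1}f$. By Lemma \ref{decay}, $f$ is a sum of two terms supported in $|x|\leq C_0R$. The first is $O(R^{-3})$, and is supported where $\tau\geq R/C_0$. The second is $O(R^{-2}|F|)$. By \eqref{kato} and the Cauchy--Schwarz inequality, the potential of the second is $O(R^{-3/2})$. Then \eqref{green1} gives
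\begin{equation}\label{ubounds}
\|u\|_\infty\leq C/R,\qquad\sG|\nabla u|^2\leq C/R^2,\qquad\|\nabla u\|_2^2\leq C/R.
\end{equation}

We next construct a cutoff around the lumps. Let $e_A$ be the push-forward of $|F_A|^2$ by the map $x/R$ to $\bR^3$. For small $\eta$, put
$$P(y)=\int\frac{d(e_A+\epsilon_0\delta_0)(y')}{\sqrt{\eta^2+|y-y'|^2}},\qquad\chi(x)=\beta\left(\frac{\log P(x/R)}{\log(1/\eta)}\right),$$
where $\beta$ is zero below $\frac13$ and one above $\frac23$. By Lemma \ref{decay}, for large $R$ the measure $e_A$ is close to a sum of at most $N$ atoms. So $\chi=1$ where $\tau\leq\eta R$, and $\chi=0$ where $\tau\geq\eta^{1/4}R$. In between, $|\nabla\chi|\leq C/(\tau\log(1/\eta))$. Hence
\begin{equation}\label{chibound}
\|\sG|\nabla\chi|^2\|_\infty\leq C/\log(1/\eta),
\end{equation}
with $C$ independent of $\eta$. For a unit vector $b\in T_A$, \eqref{dphi} gives $|\nabla\partial_b\chi|\leq C_\eta R^{-2}$.

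Define
$$w=[D^*,\chi]u,\qquad Y=\iota_vF-w,\qquad\tilde v=-\Pi Y .$$
The first estimate of the lemma follows from \eqref{proj} and \eqref{ubounds}, since $\|w\|_2\leq C_\eta R^{-1/2}$. For the second we use \eqref{LC}, with unit vectors $b,b'$. By Lemma \ref{decay}, their $L^2$ norms over $\tau\geq\eta R$ are $O(R^{-1/2})$. So \eqref{id2} gives $\langle\iota_vd_Ab,b'\rangle=O(R^{-2})$.

To treat $\partial_bw$, differentiate the equation for $u$:
$$DD^*\partial_bu=\nabla v*d_Ab+b*\nabla u+D(b*u).$$
Each term on the right has $\|\cdot\|_{-1}\leq C/R$. For the first, integrate by parts and use Hardy's inequality. For the others use \eqref{schur} and \eqref{ubounds}. Hence $\|\nabla\partial_bu\|_2\leq C/R$, and so $\|\partial_bw\|_2\leq C_\eta/R$. As $\partial_bw$ is supported in $\tau\geq\eta R$, we get $\langle\partial_bw,b'\rangle=O(R^{-3/2})$.

Finally, a direct calculation gives
$$U=(1-\chi)u+(DD^*)^{-1}\big([D,\chi]D^*u+\chi f\big).$$
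The term $(1-\chi)u$ contributes $O(R^{-2})$ to $\int|U||b||b'|$. The cutoff $\chi$ kills the first part of $f$, so $\chi f$ contributes $O(R^{-3/2})$. By \eqref{ubounds} and \eqref{chibound}, the remaining term contributes at most
$$C\|\sG(|\nabla\chi||\nabla u|)\|_\infty\leq CR^{-1}\log(1/\eta)^{-1/2}.$$
Choosing $\eta$ small and then $R$ large proves the second estimate.

Along a trajectory, $\dot A=-\iota_vF+c$, with $\|d_Ac\|_2$ bounded by \eqref{green2}. After transporting by the flow of $v$, the curvature is therefore a Lipschitz path in $L^2$. It cannot concentrate, so by Lemma \ref{compact} the trajectory does not leave $\cM$.
\end{proof}

\begin{lemma}\label{moment}
The gradient and Hessian of $\mu$ are bounded, and its gradient flow is complete on $\cM$. Where $\rho$ is large, $|\nabla\mu|\geq c>0$.
\end{lemma}

\begin{proof}
Take $Y=\iota_{\nabla x_3}F$ in \eqref{LC}. Then $|DY|\leq C(1+r)^{-2}|F|$, so $U$ is bounded by \eqref{kato} and the Cauchy--Schwarz inequality. With \eqref{id2} this bounds the Hessian. Completeness follows as in the last proof.

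Let $R=\rho(A)$ be large. Since $N$ is bounded, there is a cutoff $\beta\geq0$, equal to one near the outermost lump, such that $v=\beta\,\partial_3$ is adapted with a uniform $C_0$. By \eqref{id1} and \eqref{dphi}, $d\mu(\tilde v)=\int\beta|F|^2+o(1)\geq\epsilon_0/2$, while $|\tilde v|\leq C$.
\end{proof}

The flow of $\nabla\mu$ therefore extends to $\overline\cM$, and acts by bi-Lipschitz maps.

\subsection{A Hardy inequality}

Consider functions $f_i=\mu+\epsilon_i\rho$, $i=1,2$, with $|\epsilon_i|\leq\epsilon_*$, and levels $c_i$ with $L_0\leq|c_i|\leq\infty$. We take $\epsilon_*$ small and $L_0$ large. By Lemma \ref{moment}, the $f_i$ then increase strictly along the flow near these levels. Put
$$\Omega=\{f_1<c_1,\ f_2>c_2\}.$$
Define an operator $d$ on the $L^2$ forms on $\Omega$ as follows. A form is in its domain if its extension by zero to $\{f_1<c_1\}$ has distributional derivative in $L^2$. Thus the boundary condition is relative at the bottom and absolute at the top. Let $d^*$ be the Hilbert space adjoint, and write $|\cD\psi|^2=|d\psi|^2+|d^*\psi|^2$.

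\begin{proposition}\label{hardy}
There are $R_*$ and $C$, independent of $\Omega$, such that
$$\|\psi\|\leq C\|\rho\,\cD\psi\|$$
for every $\psi$ in the domains of $d$ and $d^*$ that vanishes on $\{\rho\leq R_*\}$.
\end{proposition}

\begin{proof}
Suppose not. Then there are regions $\Omega_i$ and forms $\psi_i\neq0$, vanishing on $\{\rho\leq i\}$, with $\|\rho\cD\psi_i\|\leq\|\psi_i\|/i$.

\medskip\noindent\emph{Step 1: a limit measure.}
Let $M(j)$ and $E(j)$ be the integrals of $|\psi_i|^2$ and $|\rho\cD\psi_i|^2$ over $2^j\leq\rho<2^{j+1}$. Put $\vartheta=1-i^{-1/2}$. Call $j$ a peak if $M(j)>0$ and $M(j)\geq\vartheta^{|l-j|}M(l)$ for all $l$. Every $l$ satisfies $M(l)\leq\vartheta^{|l-j|}M(j)$ for some peak $j$. So $\sum M\leq2i^{1/2}\sum_{\rm peaks}M$, and hence some peak $j$ has
$$\sum_l\vartheta^{|l-j|}E(l)\leq\tfrac4iM(j).$$
Put $R_i=2^j$, and normalise so that $M(j)=1$. Then $R_i\to\infty$. At any fixed distance from this peak, $\limsup M\leq1$ and $E\to0$.

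Push the measure $|\psi_i|^2$ forward by $A\mapsto e_A$, where $e_A$ is the energy measure rescaled by $R_i$. A subsequence converges locally to a nonzero measure $\varpi$ on the space of atomic measures on $\bR^3$. Each measure in the support of $\varpi$ has an atom other than the origin, and all such atoms have mass at least $\epsilon_0$. Every dyadic shell in $\rho/R_i$ has $\varpi$-mass at most $3$.

Let $a_*$ be the infimum of the masses of these atoms. Call an atom \emph{light} if it is not the origin and has mass less than $a_*+\epsilon_0/4$. The set $O\subset\supp\varpi$ of measures with a light atom is relatively open and nonempty. So $\varpi(O)>0$. We will show that $\varpi(O)=0$.

\medskip\noindent\emph{Step 2: a product chart.}
Fix a large $J$ and put $R=2^{J+1}R_i$. From here on we divide all lengths, in $\bR^3$ and in $\cM$, and the functions $\mu$ and $\rho$, by $R$. Choose $x_0$ with $|x_0|=3$ so that, for $\varpi$-almost every measure with $\rho\leq1$, no segment from $x_0$ to an atom meets another atom or the origin, other than at its end. This is possible by Fubini's theorem. Fix a small $\varepsilon$, and a much smaller $\kappa$. The symbol $o(1)$ refers to $i\to\infty$. The constants $C$ below do not depend on $J,\varepsilon,\kappa$ or $i$.

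Consider the interior of the set of instantons whose lumps lie in $B(0,2)\cup B(x_0,\varepsilon/10)$, with at least one in the second ball. Take a bump function $\beta_0$, equal to one on $B(x_0,\frac14)$ and supported in $B(x_0,\frac12)$. The cluster near $x_0$ has a mass, centre and spread
$$a=\int\beta_0\,de_A,\qquad c=\int\beta_0\,(x-x_0)\,de_A,\qquad\varsigma=\int\beta_0\,|x-x_0|\,de_A .$$
These are Lipschitz functions of $A$. By \eqref{dphi} and Lemma \ref{decay}, $|da|=o(1)$. Let $\Sigma=\{c=0\}$.

For $s\in\Sigma$ and $|y|<1$, consider the distance from the segment $[x_0,y]$ to the lumps of $s$ in $B(0,2)$. Regularising as in Lemma \ref{compact}, we find a $C$-Lipschitz function $w(s,y)$ within $o(1)$ of it. Suppose that $w>4\varepsilon$. Let $\beta$ be a bump function equal to one on $B(0,\varepsilon)$ and supported in $B(0,2\varepsilon)$, and put
$$v_t(e)=\beta\big(\,\cdot-x_0-t(y-x_0)\big)\,e\qquad(e\in\bR^3,\ 0\leq t\leq1).$$
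Let $\phi_y$ be the time one map of the fields $\widetilde{v_t(y-x_0)}$ of Lemma \ref{translate}, and set $\Phi(s,y)=\phi_y(s)$.

By \eqref{id1} and \eqref{dphi}, the energy measure is transported by $v_t$ up to $o(1)$. So the cluster moves to $y$ and the other lumps stay fixed, up to $o(1)$. In particular the fields stay adapted, and $\phi_y$ is defined.

Lemma \ref{translate} shows that $d\phi_y$ is within $C\kappa$ of parallel transport along the trajectory. Moving the centre of $\beta$ changes $v_t(e)$ only away from the lumps. The corresponding derivative of $\widetilde{v_t(e)}$ is therefore $o(1)$, so these fields are almost parallel along the trajectory. The formula for the variation of a flow gives
$$(d\phi_y)^{-1}\partial_e\phi_y=\widetilde{v_0(e)}+O(\kappa).$$
By \eqref{id1} and \eqref{dphi}, the vectors $\widetilde{v_0(e)}$ have square norm $\frac12\ell a|e|^2+o(1)$. Up to $o(1)$ they are normal to $\Sigma$ and satisfy $dc=ae$. Since $a$ is bounded above and below, $\Phi$ is a local diffeomorphism, and it pulls back the metric to one that is $C$-comparable with the product metric of $\Sigma\times\bR^3$.

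For a given $A$, the map $y\mapsto c(\phi_y^{-1}A)$ has derivative $-a\,\mathrm{Id}+O(\kappa)$. So each cluster of $A$ accounts for at most one preimage, and $\Phi$ is at most $N$ to one. Suppose that $e_A$ is close to an atomic measure with $\rho\leq\frac12$, and that the segment from $x_0$ to one of its atoms stays $5\varepsilon$ away from the others and from the origin. Then this map has a zero near that atom, so $A$ lies in the image of $\Phi$.

The same formulae give
$$\mu\circ\Phi=\mu(s)+a\,(y-x_0)_3+o(1),\qquad\partial_e(\mu\circ\Phi)=ae_3+O(\kappa).$$
The function $\rho\circ\Phi$ is locally $C$-Lipschitz, and is within $o(1)$ of a $1$-Lipschitz function of $y$. This yields the following property, if $\epsilon_*$ was chosen small in terms of $\epsilon_0$ and $C$:
\begin{equation}\label{causal}
\parbox{0.8\textwidth}{if $w\geq5\varepsilon$ at $(s,y)$ and $(s,y')$, and $y'-y$ is within $45^\circ$ of the upward vertical, then $f_1$ and $f_2$ are at least as large at $\Phi(s,y')$ as at $\Phi(s,y)$.}
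\end{equation}
For $|y-y'|\leq\varepsilon/C$ use the derivatives. Otherwise use the approximations up to $o(1)$.

\medskip\noindent\emph{Step 3: a cutoff.}
On $\Sigma\times\bR^3$ put $\chi=\chi_a\chi_\varsigma\chi_w\chi_\rho$, with factors as follows.
\begin{itemize}
\item $\chi_a$ is one for $a\leq a_*+\epsilon_0/3$ and zero for $a\geq a_*+\epsilon_0/2$.
\item $\chi_\varsigma$ is one for $\varsigma\leq\epsilon_0\varepsilon/200$ and zero for $\varsigma\geq\epsilon_0\varepsilon/100$.
\item $\chi_w=\big(1-\log\log(1/w)/\log\log(1/(5\varepsilon))\big)_+$ for $w<1/e$, and is one otherwise.
\item $\chi_\rho=\big(1-J^{-1}|\log_2(2^{J+1}\rho\circ\Phi)|\big)_+$.
\end{itemize}
The support of $\chi$ stays away from the boundary of the domain of $\Phi$. Write $\alpha=\Phi^*\psi_i$, extended by zero. Its square norm over this support is at most $CJ$ for large $i$.

We have $|d\chi_a|=o(1)$. On the support of $\varpi$, a cluster of mass less than $a_*+\epsilon_0$ is a single atom, and so has spread zero. Hence the norm of $\alpha$ over the part of $\supp\chi$ where $d\chi_\varsigma\neq0$ is $o(1)$. This is the reason for translating a light atom.

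\medskip\noindent\emph{Step 4: a homotopy.}
Let $\sigma$ be a smooth probability measure on the directions within $45^\circ$ of the upward vertical. We use the operator of Bogovski\u\i\ type \cite{Bog}
$$(P\gamma)(s,y)=\int d\sigma(e)\int_0^\infty(\iota_e\gamma)(s,y-te)\,dt .$$
On forms with bounded support in $y$, it satisfies $dP+Pd=1$. Also $|P\gamma|\leq C\,I|\gamma|$, where $I$ is convolution in $y$ with $|y|^{-2}$.

By \eqref{causal}, the form $\chi P(\chi\alpha)$ on $\{f_1<c_1\}$ involves only values of $\alpha$ on that set, and it vanishes on $\{f_2\leq c_2\}$. So its push-forward by $\Phi$ lies in the domain of $d$. Pair the identity
$$\chi^2\alpha=d\big(\chi P(\chi\alpha)\big)-d\chi\wedge P(\chi\alpha)+\chi P(d\chi\wedge\alpha+\chi\,d\alpha)$$
with $\alpha$ in the pulled-back metric, and use the definition of $d^*$ on the first term. As $I$ is symmetric, we obtain
\begin{equation}\label{riesz}
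\|\chi\alpha\|\leq C\,\big\|I\big(|d\chi||\alpha|+\chi\,\Phi^*|\cD\psi_i|\big)\big\|_{L^2(\Sigma\times\bR^3)}.
\end{equation}

On $\bR^3$, $\|Ig\|_2$ is a multiple of $\|g\|_{-1}$. So Hardy's inequality gives $\|Ig\|_2\leq C\||y|g\|_2$. For fixed $s$ and on $\supp\chi$, the function $w$ is bounded below by a multiple of the distance to $N$ lines through $x_0$. The logarithmic Hardy inequality in the planes normal to these lines gives
$$\|Ig\|_2\leq C\|w\log(1/w)\,g\|_2$$
for $g$ supported in $\supp\chi\cap\{w<1/e\}$.

Apply the second inequality to the term containing $d\chi_w$, and the first to all the others. We have $|y|\leq C\rho\circ\Phi$, so $|y||d\chi_\rho|\leq C/J$. With Steps 1 and 3, \eqref{riesz} becomes
$$\limsup_i\|\chi\alpha\|\leq\frac C{\sqrt J}+\frac{C\sqrt J}{\log\log(1/(5\varepsilon))}.$$
As $\varepsilon\to0$, $\chi_w$ tends to one at almost every light atom, by the choice of $x_0$. Step 2 shows that these atoms are covered by the chart. Hence $\int_O\chi_\rho^2\,d\varpi\leq C/J$. Letting $J\to\infty$ gives $\varpi(O)=0$, the required contradiction.
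\end{proof}

\section{Counting the Harmonic Forms}

Put $\epsilon=\epsilon_*/2$, and for large $L$ set
$$W=\{\mu-\epsilon\rho\geq-L\}\subset\overline\cM .$$
The function $\mu$ is proper and bounded below on $W$. Let $\cL_W\subset\cL$ be the subcomplex of forms supported in $W$. We now compare three spaces.

\begin{theorem}\label{chain}
The following graded vector spaces have the same dimension in each degree:
\begin{enumerate}
\item the space $\cH(\cM)$ of $L^2$ harmonic forms on $\cM$;
\item the cohomology $H^*(\overline\cM,\cL_W)$;
\item the sum, over the fixed points of $\xi$ in $\overline\cM$, of the stalk cohomologies of $\cL$, all placed in degree $\frac12\dim\cM$.
\end{enumerate}
\end{theorem}

\subsection{The fixed points}

Suppose that the flow of $\xi$ fixes an ideal instanton. Its time $2\pi$ map shows that the background connection has a parallel automorphism tending to $h^{\pm1}$. Since $X$ is simply connected and $h$ is regular, the background reduces to $T$. So it is some $A_\nu$. The small instantons must lie at the zeros of $K$, which are the centres. Conversely, all such ideal instantons are fixed.

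Over all components of $\cM(m,n)$, the fixed points are therefore indexed by
\begin{equation}\label{fixed}
(\nu_j,d_j)_{j=1}^k\in(\Lambda\times\bZ_{\geq0})^k,\qquad\sum_j\nu_j=m,\qquad\sum_j\big(\tfrac12|\nu_j|^2+d_j\big)=n .
\end{equation}
There are finitely many. By Propositions \ref{gluing} and \ref{cheeger}, the stalk of $\cL$ at such a point has even cohomology, of dimension $\prod_jp(d_j)$. The function $|\xi|=\frac12|\nabla\mu|$ is Lipschitz, and its extension to $\overline\cM$ vanishes exactly at the fixed points.

\subsection{From the fixed points to cohomology with supports}

\begin{proposition}\label{morse}
For $L\leq L'\leq\infty$, the groups $H^*(\{\mu<L'\},\cL_W)$ are identified by restriction. They lie in degree $\frac12\dim\cM$, and have the dimension of the space (3).
\end{proposition}

\begin{proof}
We first put $\mu$ in a standard form near a fixed point. Use an equivariant chart from Proposition \ref{gluing}, and let $t$ be the distance to the vertex of the model. There $\xi$ is a triholomorphic Killing field commuting with dilations and vanishing only at the vertex. So $ct\leq|\xi|\leq Ct$, with constants independent of the chart.

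Let $\mu_0$ be the homogeneous function with $\nabla\mu_0=\pm2I_3\xi$ in the model metric. By part (1) of that proposition, $|d\mu-d\mu_0|\leq C\kappa t$. Interpolate between $\mu$ and $\mu_0$ plus a constant, across a shell $t_0\leq t\leq2t_0$. For small $\kappa$, the new function still increases strictly along the flow of $\nabla\mu$ away from the fixed point. Do this at each fixed point, and call the result $\mu'$. For large $L$, the sets in the statement are unchanged.

Near $\partial W$, the flow enters $W$. Integrating forms backwards along it shows that $\cL_W$ has acyclic stalks on $\partial W$. The cohomology sheaves of $\cL$ are locally constant along the flow. Now take a point $x$ that is not fixed, and a flow box around it. The sets $W$ and $W\cap\{\mu'\geq\mu'(x)\}$ meet the flow lines of the box in closed upward intervals, with continuously varying lower ends. A constant sheaf on a line has no local cohomology with support in such an interval at its lower end. Hence $\cL_W\simeq R\Gamma_W\cL$, and the local Morse group
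$$\big(R\Gamma_{\{\mu'\geq\mu'(x)\}}\cL_W\big)_x$$
vanishes. By the non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS}, the cohomology of $\{\mu'<c\}$ changes only at the fixed points, and changes there by their local Morse groups.

At a fixed point, $\mu_0$ is the real part of a complex moment map $g$. This is holomorphic for $I_1$ and continuous on the completion, so it is holomorphic on the normalisation of the model. That normalisation is a homeomorphism, since the local links are connected. The local Morse group is then the stalk of the vanishing cycles of $g$ on the intersection complex. Vanishing cycles preserve perversity \cite[\S8.6 and \S10.3]{KS}, and by the previous paragraph they are locally supported at the vertex. So the group lies in the middle degree, which is even.

Its Euler characteristic is that of the stalk of $\cL$, minus that of $\cL$ on $\{\mu_0<0\}$. The latter is zero, because the torus generated by $\xi$ acts on this set without fixed points. Thus the Morse group has dimension $\prod_jp(d_j)$. All these groups lie in the same degree, so their dimensions add.
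\end{proof}

\subsection{From harmonic forms to cohomology with supports}

We construct an injection of (1) into (2). Take $L$ so large that $\rho>R_*$ on
$$\Omega_-=\{\mu-2\epsilon\rho<-L\}.$$
Let $\psi\in\cH(\cM)$. Let $\beta$ be a form on $\Omega_-$, in the domain of $d^*$, with $\rho\,d^*\beta\in L^2$. Projecting $\beta$ onto $\ker d$ changes neither $d^*\beta$ nor $\langle\psi,\beta\rangle$. So Proposition \ref{hardy} gives
$$|\langle\psi,\beta\rangle|\leq C\|\psi\|\,\|\rho\,d^*\beta\| .$$
By the Riesz representation theorem, $\psi=d\alpha$ on $\Omega_-$, where $\alpha/\rho\in L^2$ and $\alpha$ depends linearly on $\psi$.

Let $\chi$ be a function of $(\mu-2\epsilon\rho+L)/(\epsilon\rho)$, equal to one below $-1$ and zero above $-\frac12$. Then $|d\chi|\leq C/\rho$, and
$$z=\psi-d(\chi\alpha)$$
is a closed $L^2$ form supported in $W$. We send $\psi$ to its class.

Reversing the direction $x_3$, we obtain in the same way a closed $L^2$ form $z'=*\psi-d(\chi'\alpha')$, supported in $W'=\{\mu+\epsilon\rho\leq L\}$. The primitives lie in $\rho L^2$. So Proposition \ref{cheeger}(2), applied with cutoffs of gradient $O(1/\rho)$ tending to one, gives
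$$\|\psi\|^2=\int z\wedge z'.$$
Suppose that $z=d\gamma$, with $\gamma$ a section of $\cL_W$. Since $W\cap W'$ is compact, the integral vanishes, and $\psi=0$. The map is therefore injective. In particular $\cH(\cM)$ is finite-dimensional and lies in the middle degree.

\subsection{From cohomology with supports to harmonic forms}

Let $b$ be the dimension in Proposition \ref{morse}, and put
$$\Omega_L=\{\mu<L,\ \mu-\epsilon\rho>-L\}.$$
These sets are relatively compact in $\overline\cM$ and exhaust it as $L\to\infty$. The restriction isomorphism
$$H^*(\{\mu<L+1\},\cL_W)\longrightarrow H^*(\{\mu<L\},\cL_W)$$
factors through the cohomology of the operator $d$ on $\Omega_L$. The target is the cohomology of a complex of Fr\'echet spaces. It is finite-dimensional, and hence Hausdorff. So the map also factors through the reduced cohomology of $d$, which is $\ker d\cap\ker d^*$. There are thus $b$ orthonormal forms $\psi_L^1,\dots,\psi_L^b$ in this kernel.

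Apply Proposition \ref{hardy} to $\chi\psi_L^j$, where $\chi$ increases linearly in $\log\rho$ from zero at $R_*$ to one at $R$. This gives
$$\|\psi_L^j\|_{L^2(\rho\geq R)}\leq C/\log(R/R_*),$$
uniformly in $L$. By Proposition \ref{cheeger}(3), a subsequence converges strongly on each compact subset of $\overline\cM$ as $L\to\infty$. With the uniform bound on the tails, it converges in $L^2(\cM)$. The limits are $b$ orthonormal forms that are closed and coclosed, hence smooth. So $\dim\cH(\cM)\geq b$, which completes the proof of Theorem \ref{chain}.

\begin{proof}[Proof of Theorem \ref{main}]
Sum Theorem \ref{chain} over the components of $\cM(m,n)$. Each fixed point \eqref{fixed} lies in the closure of exactly one component, and contributes $\prod_jp(d_j)$. Hence
$$\sum_{m,n}\dim\cH(m,n)\,e^mq^n=\Big(\sum_{\nu\in\Lambda}\sum_{d\geq0}p(d)\,e^\nu q^{|\nu|^2/2+d}\Big)^k .$$
By \eqref{stalk}, this is \eqref{character}.
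\end{proof}

\section{Conclusion}

The number of $L^2$ harmonic forms on the instanton moduli spaces is the one that Witten predicted, and each part of formula \eqref{character} has a geometric source. The $k$ factors come from the centres. The sum over the lattice comes from the Abelian instantons. The product in the denominator comes from the cones of small instantons sitting at a centre. The holonomy $\lambda$ and the positions of the centres do not appear.

{\it The action of the algebra:} The proof gives an isomorphism of $\cH(\cM)$ with $H^*(\overline\cM,\cL_W)$, and the latter is filtered by vanishing cycles at the fixed points. This is close to the setting of \cite{BFN2,Nak}, in which the generators of the algebra are to be built from rank one subgroups. It would be interesting to express them as operators on harmonic forms.

{\it Other holonomies and base spaces:} Regularity of $h$ is essential to Lemma \ref{decay}, and so to the confinement of tangent vectors near the lumps. We make no claim for singular holonomy. For the $D_k$ ALF spaces the clusters still move in three dimensions, but there is no circle action to provide the function $\mu$. For ALG spaces they move in two dimensions, where the Hardy inequality used in Section 4 fails. Both cases would need a further idea.

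\end{document}
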